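# Positive sectional curvature on $S^2\times S^{4m-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^2\times S^{4m-1}$ admits a metric of positive sectional curvature for every $m\ge2$. Thus, in infinitely many dimensions, there are closed simply connected positively curved manifolds that do not have the rational cohomology of a compact rank one symmetric space.

## 1. Introduction

A long-standing problem is whether positively curved manifolds of large dimension must have the topology of a compact rank one symmetric space (CROSS).

**Previous results.** Apart from the CROSSes, the classical closed simply connected examples lie in dimensions 6, 7, 12, 13 and 24. They are due to Berger, Wallach, Aloff–Wallach, Eschenburg and Bazaikin (see [Z]), and to Dearricott and Grove–Verdiani–Ziller. In unbounded dimensions, Wilking [W] and Tapp [T1] found nonnegatively curved examples with positive curvature on a dense set and at a point, respectively.

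Preprints of 2026 give positive curvature on:

- $S^2\times S^2$ (Brendle–Hung [BH]);
- $S^2\times S^3$ and $S^3\times S^3$ (Guo–Fang–Lu [GFL1, GFL2]);
- circle bundles over $S^2\times S^2$ (Ottenburger [O]);
- $S^7\times S^7$ (Li–Petersen [LP]);
- exotic spheres, in dimension 7 (Ouyang [Ou], He–Liu–Yau [HLY]) and in infinitely many dimensions (Galaz-García [GG]).

As far as I know, every previous simply connected example above dimension 24 is homeomorphic to a CROSS. The problem is posed in [DDGR] even for the weaker conditions $\mathrm{Ric}_k>0$: for fixed $k$, do infinitely many dimensions contain an example that is not topologically a CROSS?

**Theorem.** *For every $m\ge2$, the manifolds $S^2\times S^{4m-1}$ and $S^2\times\mathbb{RP}^{4m-1}$ admit Riemannian metrics of positive sectional curvature.*

The manifold $S^2\times S^{4m-1}$ is simply connected, has odd dimension, and has $b_2=1$. So it is not a rational CROSS, and the question above has a positive answer for every $k\ge1$. The theorem also gives positively curved product manifolds of arbitrarily large dimension. None of the 2026 results is used in the proof.

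**Method.** Tapp [T1] works on bundles whose fibers are not totally geodesic. He expresses the condition for a zero-curvature plane as the vanishing of a bracket, moves that bracket along a curve, and shows that its squared norm has positive second derivative. This yields nearby points of positive curvature.

We put such squared norms into the fiber metric. Their second derivatives along horizontal geodesics then become curvature, and this can be arranged at every point. The curvature criterion we use is a variant of those of Chaves–Derdziński–Rigas [CDR] and Tapp [T2]. Tapp observed in [T3] that the obstacle to applying his criterion is the construction of suitable connections. Our connection perturbs a sum of $m$ nearly equal homogeneous connections of Cheeger type. The quadratic forms in Section 4 are in the spirit of Kalman's observability criterion and of hypocoercivity [V].

**Parameters.** Fix $m\ge2$. We choose small positive numbers in the order
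$$\nu,\quad\tau,\quad\eta,\quad\rho,\quad\delta,\quad r,$$
with $\rho\le\tau$, and we put $\varepsilon=\tau^3$. Constants in terms written $O(\delta^j)$ may depend on $\nu,\tau,\eta,\rho$. Other constants $c,C>0$ are independent of $\eta,\rho,\delta$ unless indicated.

## 2. A curvature criterion

Let $B$ be a closed oriented surface with Gauss curvature $K\ge\frac12$, and let $J$ be rotation by $\pi/2$. Let $\mathcal E\to B$ be a Euclidean bundle of rank at least 3 with a metric connection, and let $M$ be its unit sphere bundle.

Let $\mathcal Y$ be the compact manifold of triples $(X,v,w)$ over a common point, where $X\in TB$ is a unit vector and $v,w\in\mathcal E$ are orthonormal. We use two derivatives on $\mathcal Y$.

- A dot is the derivative along *the flow*, in which $X$ follows its geodesic and $v,w$ are parallel.
- A prime is the derivative along $(X,\ v\cos t+w\sin t,\ -v\sin t+w\cos t)$.

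Put $\omega=\langle R^\nabla(X,JX)v,w\rangle$. A *vertical form* is a smooth field of quadratic forms on the vertical bundle of $M$. We view it as a function on $\mathcal Y$ that is quadratic in $w$ and independent of $X$. Likewise a *horizontal form* is quadratic in $X$ and independent of $w$.

**Proposition 2.1.** *Suppose that a vertical form $h$ and a horizontal form $\psi$ satisfy*
$$\omega^2-4\dot\omega^2+\ddot h+\psi''>0\quad\text{on }\mathcal Y.\tag{2.1}$$
*Then $M$ admits positive sectional curvature.*

*Proof.* Declare the horizontal and vertical spaces orthogonal. Give them the metrics $g_B-\frac12r^4\psi$ and $r^2(g_{\rm round}-\frac12r^2h)$. For orthonormal horizontal $e_1,e_2$ and orthonormal vertical $u_1,u_2$, we claim that as $r\to0$,
$$\begin{aligned}
\sec(e_1,e_2)&=K+O(r^2),& \sec(e_i,u_j)&=\tfrac14r^2(\omega^2+\ddot h+\psi'')+O(r^3),\\
\sec(u_1,u_2)&=r^{-2}+O(1),& |\mathrm{Rm}(e_1,e_2,e_i,u_j)|&=\tfrac12r|\dot\omega|+O(r^2).
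\end{aligned}$$
The right sides are evaluated with $X,w$ in the directions of $e_i,u_j$. We also claim that components of $\mathrm{Rm}$ with exactly two vertical entries are $O(1)$, and those with three are $O(r)$.

First take $\psi=0$, so that $M\to B$ is a Riemannian submersion. In orthonormal frames, O'Neill's tensors satisfy $\mathsf A=O(r)$ and $\mathsf T=O(r^2)$, and
$$\langle\mathsf A_{e_1}e_2,u_j\rangle=\pm\tfrac12r\omega+O(r^3).$$
A horizontal covariant derivative preserves these orders, and a vertical one costs a factor $r^{-1}$. O'Neill's equations [ON] then give all the claims except the formula for $\sec(e_i,u_j)$.

For that formula, the parallel vector $w/r$ defines a Jacobi field $U$ along a horizontal geodesic. It satisfies $|U|^2=1-\frac12r^2h$ and $|\nabla_XU|^2=\frac14r^2\omega^2+O(r^4)$. Now use
$$\mathrm{Rm}(X,U,U,X)=|\nabla_XU|^2-\tfrac12\tfrac{d^2}{ds^2}|U|^2.$$

Next add the horizontal tensor $q=-\frac12r^4\psi$. We have $\nabla q=O(r^3)$ and $\nabla^2q=O(r^2)$, and second derivatives involving a horizontal direction are $O(r^3)$. So every curvature component changes by $O(r^2)$. The change in $\sec(e_i,u_j)$ is
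$$-\tfrac12(\nabla^2_{u_j,u_j}q)(e_i,e_i)+O(r^3)=\tfrac14r^2\psi''+O(r^3).$$
This proves the claims.

Given a 2-plane, diagonalize on it the squared length of the horizontal part. This gives an orthonormal basis $\cos\theta_i\,e_i+\sin\theta_i\,u_i$, $i=1,2$. Put
$$x_0=\cos\theta_1\cos\theta_2,\quad x_1=r\cos\theta_1\sin\theta_2,\quad x_2=r\sin\theta_1\cos\theta_2,\quad x_3=r^{-1}\sin\theta_1\sin\theta_2.$$
Since $r^{-2}x_1x_2=rx_0x_3$, the curvature of the plane is
$$Kx_0^2+x_3^2+\sum_{i=1}^2\Big(\tfrac14(\omega^2+\ddot h+\psi'')_i\,x_i^2\pm\dot\omega_i\,x_0x_i\Big)+O(r)\sum_{i=0}^3x_i^2.$$
The subscripts $1,2$ on the coefficients refer to $(e_1,u_2)$ and $(e_2,u_1)$. By (2.1) and $K\ge\frac12$, the main term is uniformly positive definite. ∎

## 3. The base and the connection

### The base

Let
$$P=\begin{pmatrix}0&0&1\\0&1&1\\1&1&0\end{pmatrix}.$$
For a covector $\xi$ at $x\in S^2\subset\mathbb R^3$, put $A=\xi\times x$. Give $B=S^2$ the metric whose dual norm is
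$$|\xi|^2=|A|^2+\tau\langle PA,A\rangle.$$
This is the Poisson sphere, a quotient of a left-invariant metric on $SO(3)$. It depends smoothly on $\tau$ and is round for $\tau=0$. Hence $K=1+O(\tau)$ and $dK=O(\tau)$.

Use the metric to view $A$ as an $\mathbb R^3$-valued one-form, with third component $\alpha$. For a unit vector $X$, put $a=A(X)$ and $b=A(JX)$. Then $|a|=1+O(\tau)$. The angular momentum brackets give Euler's equation along geodesics:
$$\dot a=\tau\,a\times Pa.\tag{3.1}$$
Let $\mathcal L$ denote the derivative along the vector field $a\times Pa$ on $\mathbb R^3$.

**Lemma 3.1.** *The functions $a_3,\mathcal La_3,\mathcal L^2a_3$ have no common zero in $\mathbb R^3\setminus\{0\}$. There is a quadratic form $q$ with $a_3^2+\mathcal L^2q>0$ on the unit sphere.*

*Proof.* We have
$$\mathcal La_1=a_2(a_1+a_2)-a_3(a_2+a_3),\quad \mathcal La_2=a_3^2-a_1(a_1+a_2),\quad \mathcal La_3=a_1a_2+a_3(a_1-a_2).$$
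Where $a_3=\mathcal La_3=0$, this gives $a_1a_2=0$ and $\mathcal L^2a_3=a_2^3-a_1^3\ne0$. At those points
$$\mathcal L^2\big(a_3(a_2-a_1)\big)=a_1^4+a_2^4>0.$$
On the circle $a_3=0$ we have $\mathcal L^2(a_3^2)=2(\mathcal La_3)^2$. So $q_0=Ca_3^2+a_3(a_2-a_1)$ satisfies $\mathcal L^2q_0>0$ on that circle for large $C$. Take $q$ to be a small positive multiple of $q_0$. ∎

The matrix $P$ has distinct eigenvalues. We will use the classical solution of (3.1) by Jacobi elliptic functions, or by $\tanh$ and $\operatorname{sech}$ on the separatrices [LL, §37]. It shows that every nonconstant solution extends meromorphically to $\mathbb C$ with a nonzero purely imaginary period.

### The connection

Let $\mathcal E=(\mathbb C\oplus TB)^m$. Since $\mathbb R\oplus TS^2$ is trivial, $M=S^2\times S^{4m-1}$.

A unit vector $X$ identifies its tangent plane with $\mathbb C$. We always write $v,w$ in this frame, as vectors in $\mathbb C^{2m}$ with blocks $v_j=(v_j^0,v_j^1)$. Define
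$$(Dv)_j=(0,iv_j^1),\qquad Zv=\tfrac i2v,\qquad v_j^\pm=\tfrac1{\sqrt2}(v_j^0\pm iv_j^1).$$
A function on $\mathcal Y$ is independent of $X$ exactly when it is invariant under the rotations
$$\mathrm{rot}_\theta(X,v,w)=(e^{i\theta}X,\ e^{-\theta D}v,\ e^{-\theta D}w).$$

Put $\lambda_j=2^j$ and $t_j=\frac\nu2+\rho\lambda_j$. The differences $\lambda_k-\lambda_j$ for $j<k$ are distinct, and so are the sums. Let $c_{jk}=1$ for $j\ne k$, and let $c_{jj}=j^2$. Define skew real-linear maps
$$(Tv)_j^\pm=\pm it_jv_j^\pm,\qquad (Ev)_j^\pm=\mp\sum_kc_{jk}\overline{v_k^\mp},\qquad \Lambda=T+\delta E.$$

Write $\xi_j^\pm=(v_j^\pm,w_j^\pm)\in\mathbb C^2$. We use the following functions on $\mathcal Y$:
$$p_{jk}=\det(\xi_j^+,\xi_k^-),\qquad f_{jk}^+=\det(\xi_j^+,\xi_k^+),\qquad f_{jk}^-=\overline{\det(\xi_j^-,\xi_k^-)},$$
$$y_j=\det(\xi_j^+,\overline{\xi_j^-}),\qquad Y=\tfrac12\sum_jy_j,\qquad z=\langle Zv,w\rangle,\qquad S_0=\langle Dv,w\rangle=z+\operatorname{Im}Y,$$
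$$s_{jk}=p_{jk}+p_{kj},\qquad \sigma=\sum_jj^2p_{jj},\qquad \Pi=\sigma+\sum_{j<k}s_{jk},\qquad I+iR=\delta\Pi.$$
Here $I,R$ are real. Put $|p|^2=|\sigma|^2+\sum_{j\ne k}|p_{jk}|^2$.

The functions $z$ and $\operatorname{Im}y_j$ are independent of $X$. The identity
$$v_j^+w_k^--v_j^-w_k^+=i(v_j^1w_k^0-v_j^0w_k^1)$$
shows that
$$\mathrm{rot}_\theta\ \text{multiplies each of }s_{jk},\ \sigma,\ \Pi\text{ by }e^{-i\theta}.\tag{3.2}$$

We have $\langle Ev,w\rangle=\operatorname{Re}\Pi$ and $(Tv)_j=t_j(-v_j^1,v_j^0)$. Consequently
$$e^{\theta D}\Lambda e^{-\theta D}=\cos\theta\,\Lambda+\sin\theta\,[D,\Lambda].$$
So there is an $\mathfrak{so}(\mathcal E)$-valued one-form $\beta$ with $\beta(X)=\Lambda$ in the frame $X$, for every unit $X$. It is parallel for the Levi-Civita connection $\nabla^0$. Our connection is
$$\nabla=\nabla^0-\beta-\varepsilon\alpha Z.$$

Along the flow, $\dot v=\mathcal Av$ and $\dot w=\mathcal Aw$, where $\mathcal A=\Lambda+\varepsilon a_3Z$. Direct differentiation gives
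$$\begin{aligned}
\dot z&=R,&\dot p_{jk}&=i(t_j-t_k+\varepsilon a_3)p_{jk}+O(\delta),\\
\dot y_j&=2it_jy_j+\delta\sum_k(f_{jk}^++f_{jk}^-),\quad&\dot f_{jk}^\pm&=i(t_j+t_k\pm\varepsilon a_3)f_{jk}^\pm+O(\delta).
\end{aligned}\tag{3.3}$$
The $O(\delta)$ terms remain $O(\delta)$ after differentiation.

Since $\beta(JX)=[D,\Lambda]$, the curvature is
$$R^\nabla(X,JX)=-KD+[\mathcal A,[D,\Lambda]]-\varepsilon\,d\alpha(X,JX)Z-\varepsilon b_3[Z,\Lambda].$$
Also $\dot S_0=\langle[D,\Lambda]v,w\rangle$ and $\ddot S_0=\langle[[D,\Lambda],\mathcal A]v,w\rangle$. Hence, exactly,
$$-\omega=KS_0+\ddot S_0+\varepsilon\big(d\alpha(X,JX)\,z+b_3R\big).\tag{3.4}$$

Thus $\omega^2$ essentially controls the single function $S_0$. We will use $\ddot h$ to pass this control from $S_0$ to $z$, then to $\Pi$, and then to all of $p$. The functions $f^\pm_{jk}$ handle the planes that remain.

## 4. Two convexity lemmas

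**Lemma 4.1.** *Let $\mathbb A$ be a real square matrix and $\ell$ a real linear functional with $\bigcap_{k\ge0}\ker(\ell\mathbb A^k)=0$. There are a Hermitian form $H$ and constants $c,C>0$ such that every complex curve $u(s)$ and every $\kappa>0$ satisfy*
$$|\ell u|^2+\kappa^{-2}\frac{d^2}{ds^2}H(u)\ge c\big(|u|^2+\kappa^{-2}|\dot u|^2\big)-C\,|\kappa^{-2}\ddot u-\mathbb Au|^2.$$

*Proof.* Rescale $s$ so that $\kappa=1$. Put $u_t=\ell(e^{t\mathbb A}u)$ and $H(u)=\int_0^1(1-t)|u_t|^2dt$. If $\ddot u=\mathbb Au$, then $\partial_s^2|u_t|^2=2|\dot u_t|^2+\partial_t|u_t|^2$. Integration by parts gives
$$|\ell u|^2+\frac{d^2}{ds^2}H(u)=\int_0^1\big(|u_t|^2+2(1-t)|\dot u_t|^2\big)\,dt.$$
By hypothesis this is positive definite in $(u,\dot u)$. In general there is an additional term $O(|u|\,|\ddot u-\mathbb Au|)$, which Young's inequality absorbs. ∎

By (3.3),
$$\dot R=\varepsilon a_3I+\mathfrak r_1,\qquad \dot I=-\varepsilon a_3R+\mathfrak r_2,\qquad \mathfrak r:=\sum_{i=1}^2(|\mathfrak r_i|+|\dot{\mathfrak r}_i|)\le C\delta\rho|p|+O(\delta^2).\tag{4.1}$$

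**Lemma 4.2.** *For each $C_1>0$ there is a vertical form $h_2$ such that, for small $\tau$,*
$$\ddot h_2\ge2C_1R^2+c\tau^5I^2-C\sqrt\tau\,(z^2+R^2+\tau^5I^2)-C_\tau\mathfrak r^2.$$
*Here $c$ and $C$ are independent of $\tau$.*

*Proof.* By (3.2), the vector $F=aI+bR\in\mathbb R^3$ is independent of $X$. With $q$ from Lemma 3.1, set
$$h_2=C_1z^2+\tau^2zF_3+\tau^3q(F).$$
First omit $\mathfrak r_1,\mathfrak r_2$. The vector $b$ and its derivatives are bounded, so
$$\dot F=\dot aI+O(|R|+\tau^3|I|),\qquad \ddot F=\ddot aI+O(|R|+\tau^3|I|).$$
Using $\dot a=O(\tau)$ and $\ddot a=O(\tau^2)$, we get
$$\begin{aligned}
\tfrac{d^2}{ds^2}z^2&=2R^2+O(\tau^3|zI|),\\
\tau^2\tfrac{d^2}{ds^2}(zF_3)&=\tau^5a_3^2I^2+O\big(\tau^2R^2+\tau^2|zR|+\tau^3|RI|+\tau^4|zI|\big),\\
\tau^3\tfrac{d^2}{ds^2}q(F)&=\tau^5(\mathcal L^2q)(a)I^2+O\big(\tau^3R^2+\tau^3|RI|+\tau^6I^2\big).
\end{aligned}$$
Every error is $O(\sqrt\tau)(z^2+R^2+\tau^5I^2)$, and $a_3^2+\mathcal L^2q\ge c$.

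Restoring $\mathfrak r_1,\mathfrak r_2$ adds $O\big(\mathfrak r(|z|+|R|+|I|+\mathfrak r)\big)$. Young's inequality finishes the proof. ∎

## 5. The derivatives of $S_0$

We need estimates that are uniform as $\rho\to0$. Consider the free module over $\mathbb C[\tau,\varepsilon,\rho,a_1,a_2,a_3]$ on the symbols $y_j$ and $\delta f_{jk}^\pm$ ($j<k$), with the convention $f_{kj}^\pm=-f_{jk}^\pm$. Define a derivation $\mathcal D$ that kills $\tau,\varepsilon,\rho$ by
$$\mathcal Da=\tau\,a\times Pa,\qquad \mathcal Dy_j=2i\rho\lambda_jy_j+\sum_k(\delta f_{jk}^++\delta f_{jk}^-),$$
$$\mathcal D(\delta f_{jk}^\pm)=i(\rho\lambda_j+\rho\lambda_k\pm\varepsilon a_3)\,\delta f_{jk}^\pm.$$
Each element $G$ of the module defines a function on $\mathcal Y$. By (3.3), $\dot G=(i\nu+\mathcal D)G+O(\delta^2)$.

For $k\ge1$ put $S_k=\operatorname{Im}\,(i\nu+\mathcal D)^kY$. Then
$$\dot S_0=S_1+R,\qquad \dot S_k=S_{k+1}+O(\delta^2)\quad(k\ge1).\tag{5.1}$$

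Give $\tau,\varepsilon,\rho,\delta f^\pm_{jk}$ degree 1, and give $a,y_j$ degree 0. Then $\mathcal D^kY$ is homogeneous of degree $k$. The module is Noetherian, so for some $n\ge1$ depending only on $m$,
$$\mathcal D^nY=\sum_{k<n}\gamma_k\mathcal D^kY.$$
We may take $\gamma_k$ homogeneous of degree $n-k\ge1$. Put
$$N^2=z^2+\sum_{k<n}|\mathcal D^kY|^2.$$
Applying $\mathcal D$ repeatedly to the relation, and using $\varepsilon,\rho\le\tau$, gives
$$|\mathcal D^kY|\le C_k\tau N\qquad(k\ge n).\tag{5.2}$$

**Lemma 5.1.** *If $\tau$ is small in terms of $\nu$, then*
$$N\le C_\nu\sum_{k=0}^{2n}|S_k|,\qquad \Big|\sum_{j=0}^n\binom nj\nu^{2n-2j}S_{2j+2}\Big|\le C_\nu\tau N.$$
*Moreover, $S_{2k}$ is the sum of a function independent of $X$ and a function $\delta\rho\Phi_k$. Both are linear in $w$. The function $\Phi_k$ is smooth, polynomial in $\rho$, independent of $\delta$, and invariant under $\mathrm{rot}_\pi$. Also $\Phi_0=0$.*

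*Proof.* By (5.2), up to an error $O(\tau N)$, the number $S_k$ is the $k$-th derivative at $s=0$ of
$$z+\operatorname{Im}\Big(e^{i\nu s}\sum_{l<n}\frac{s^l}{l!}\mathcal D^lY\Big).$$
This expression parametrizes bijectively the real solutions of $\partial_s(\partial_s^2+\nu^2)^nu=0$. Such a solution is determined by its derivatives of order at most $2n$. This gives the first estimate.

The sum in the second estimate equals $\operatorname{Im}\,(i\nu+\mathcal D)^2(2i\nu+\mathcal D)^n\mathcal D^nY$, so (5.2) applies.

The $y$-part of $S_{2k}$ is $\frac12\sum_j(-4t_j^2)^k\operatorname{Im}y_j$, which is independent of $X$. At $\rho=0$, antisymmetry of $f^\pm_{jk}$ gives $\mathcal DY=0$. Hence the $f$-part is divisible by $\delta\rho$.

Finally, $\mathrm{rot}_\pi$ exchanges $v^+$ with $v^-$ and $w^+$ with $w^-$. Pullback by $\mathrm{rot}_\pi$ followed by complex conjugation acts by
$$a\mapsto-a,\qquad y_j\mapsto-y_j,\qquad f^\pm_{jk}\mapsto f^\mp_{jk}.$$
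This antilinear involution anticommutes with $i\nu+\mathcal D$. So $S_{2k}$, and hence $\Phi_k$, is invariant under $\mathrm{rot}_\pi$. ∎

Next we eliminate the $y_j$. Define $o_0,o_1,\dots$ by
$$\delta o_0=\sum_{j<k}(\lambda_j-\lambda_k)\prod_{l\ne j,k}(\mathcal D-2i\rho\lambda_l)\,(\delta f_{jk}^++\delta f_{jk}^-),\qquad \delta o_l=\mathcal D^l(\delta o_0).$$
These functions do not depend on $\delta$. By the Noetherian property, there is $L=L(m)$ such that all the $o_l$ vanish wherever $o_0,\dots,o_L$ do. Put $o=(o_0,\dots,o_L)$.

The definition of $\mathcal D$ gives $\prod_j(\mathcal D-2i\rho\lambda_j)Y=i\rho\,\delta o_0$. It also gives $\mathcal D^kY=\frac12\sum_j(2i\rho\lambda_j)^ky_j+O(\delta)$. Using (5.2), and inverting a Vandermonde matrix for the second estimate, we obtain
$$\delta\rho|o|\le CN,\qquad |y_j|\le C_\rho(N+\delta).\tag{5.3}$$

## 6. The remaining planes

Put
$$\Delta^2=z^2+\sum_j|y_j|^2+|p|^2,\qquad \mathcal Z=\{\Delta=0\},\qquad \vartheta=\min_\pm\big(|v^\pm|+|w^\pm|\big).$$
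By (3.3), the flow with $\delta=0$ preserves $\mathcal Z$.

For $j<k$, let $\Sigma_{jk}$ be the set of unit vectors $v$ supported in blocks $j,k$ with
$$j^2v_j^+v_j^-=k^2v_k^+v_k^-,\qquad |v_j^+|^2-|v_j^-|^2=|v_k^+|^2-|v_k^-|^2.\tag{6.1}$$
Let $\mathcal Z_{jk}\subset\mathcal Z$ consist of the triples with $v\in\Sigma_{jk}$ and
$$(w_j^+,w_j^-,w_k^+,w_k^-)=\pm i\,(v_j^+,-v_j^-,-v_k^+,v_k^-).$$
Let $\mathcal Z_*$ be the union of the compact sets $\mathcal Z_{jk}$.

The equations (6.1) imply that $v_j^+v_k^+$ and $v_j^-v_k^-$ are not both zero. Indeed, suppose that $v_k^+=0$; the other cases are symmetric. If also $v_k^-=0$, then (6.1) forces $v=0$. If $v_k^-\ne0$, the second equation gives $v_j^-\ne0$. Thus
$$v_j\ne0,\quad v_k\ne0,\quad (f_{jk}^+,f_{jk}^-)\ne(0,0)\qquad\text{on }\mathcal Z_{jk}.\tag{6.2}$$

**Lemma 6.1.** *We have $\mathcal Z\subset\{\vartheta=0\}\cup\mathcal Z_*$. Outside any open neighborhood $U$ of $\mathcal Z_*$, we have $\vartheta\le C_U\Delta$.*

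*Proof.* We start with an algebraic observation. Suppose that vectors $\xi_j^\pm$ span $\mathbb C^2$, that neither family is identically zero, and that
$$p_{jk}=0\ \ (j\ne k),\qquad \sigma=0,\qquad y_j=0.\tag{6.3}$$
Let $\mathcal I^\pm=\{j:\xi_j^\pm\ne0\}$. Join $j\in\mathcal I^+$ to $k\in\mathcal I^-$ when $p_{jk}=0$, that is, when the two vectors are proportional. This bipartite graph is disconnected, because the vectors span $\mathbb C^2$.

If $|\mathcal I^+\cap\mathcal I^-|\le1$, then (6.3) makes the graph complete. If $\mathcal I^+\cap\mathcal I^-$ contains two indices and either set contains a third, the edges with $j\ne k$ already connect the graph. Hence $\mathcal I^+=\mathcal I^-=\{j,k\}$ for some $j<k$.

So $\xi_j^+,\xi_k^-$ span one line and $\xi_j^-,\xi_k^+$ span another. Since $y_j=0$, these lines are complex conjugates. They are therefore $\mathbb C(1,\mu)$ and $\mathbb C(1,\bar\mu)$ with $\mu\notin\mathbb R$.

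Now take a point of $\mathcal Z$. The vectors $\xi_j^\pm$ span $\mathbb C^2$, since otherwise $w=\pm iv$ and $z\ne0$. If $\vartheta\ne0$, the observation applies. Orthonormality gives $\mu=\pm i$, and $\sigma=z=0$ becomes (6.1). This proves the first assertion.

For the second, it suffices by compactness to work near a point of $\mathcal Z\setminus\mathcal Z_*$. Say that $\xi^-=0$ there. The equations (6.3) are real-linear in $\xi^-$ for fixed $\xi^+$.

If they had a nonzero solution for this $\xi^+$, the observation would show that $\xi^+$ is supported in two blocks, on conjugate lines. Orthonormality and $z=0$ would then put our point in $\mathcal Z_*$. So this linear system is injective at the point, and uniformly injective nearby. This gives $|\xi^-|\le C\Delta$. ∎

**Lemma 6.2.** *Fix a small $\tau>0$.*

1. *For $\rho=0$, the function $o$ has no zero on $\mathcal Z_*$.*
2. *For all sufficiently small $\rho>0$, it has no zero on $\mathcal Z\cap\{\vartheta=0\}$.*

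*Proof.* Let $a(s)$ solve (3.1), and put $\varphi(s)=\varepsilon\int_0^sa_3$. By Lemma 3.1, $\varphi$ is nonconstant. The $o_l$ are the derivatives at $0$ of the analytic function
$$\sum_{j<k}(\lambda_j-\lambda_k)\prod_{l\ne j,k}(\partial_s-2i\rho\lambda_l)\Big[e^{i\rho(\lambda_j+\lambda_k)s}\big(f_{jk}^+e^{i\varphi}+f_{jk}^-e^{-i\varphi}\big)\Big],\tag{6.4}$$
in which the $f^\pm_{jk}$ are held constant. If $o=0$, this function vanishes identically.

(1) On $\mathcal Z_{jk}$ only one pair contributes. If (6.4) vanishes with $\rho=0$, then $f_{jk}^+e^{i\varphi}+f_{jk}^-e^{-i\varphi}$ is a bounded polynomial, hence constant. Since $\varphi$ is nonconstant, both coefficients vanish. This contradicts (6.2).

(2) Say $\xi^-=0$; the other case is symmetric. Then $f^-=0$. Some $f_{jk}^+$ is nonzero, because the $\xi_j^+$ span $\mathbb C^2$.

Suppose first that $a_3(s)$ is constant. Lemma 3.1 and compactness give $|a_3|\ge c$. For small $\rho$, all the numbers $\varepsilon a_3+\rho(\lambda_j+\lambda_k-2\lambda_l)$ are then nonzero. So (6.4) is a nontrivial sum of exponentials with distinct frequencies.

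Suppose next that $a_3(s)$ is nonconstant. After division by $e^{i\varphi}$, the function (6.4) has the form
$$\sum_{j<k}f_{jk}^+\,e^{i\rho(\lambda_j+\lambda_k)s}\,Q_{jk}(a(s))$$
with polynomials $Q_{jk}$. Translation by an imaginary period of $a$ multiplies the summands by distinct constants. So if the sum vanishes, each summand vanishes.

But $Q_{jk}(a(s))\equiv0$ is impossible. For $m=2$, the polynomial $Q_{jk}$ is a nonzero constant. For $m>2$, its vanishing would make $e^{i\varphi}$ a finite sum of exponentials with real frequencies. Such a sum has constant modulus only if it has a single term, as one sees from the highest frequency in its squared modulus. Then $a_3$ would be constant. ∎

### Removing the dependence on $X$

A vertical form cannot involve the functions $\Phi_k$, since they depend on $X$. We show that on most of $\mathcal Z$, the point of $M$ determines $\pm X$.

For $j<k$, consider the two subspaces
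$$V_{jk}^\pm=\{v:\ v_k=\pm(j/k)v_j,\ \ v_l=0\text{ for }l\ne j,k\}.$$
Their unit spheres are pairwise disjoint. Let $\mathcal Q$ be the union of these spheres. Each subspace is invariant under $D$ and $Z$, and under $T$ when $\rho=0$.

Let $\Sigma_0$ be the set of unit vectors with $v^+=0$ or $v^-=0$, and put $\Sigma=\Sigma_0\cup\bigcup\Sigma_{jk}$. Call a complex function $\zeta$ *equivariant* if $\zeta(e^{-\theta D}v)=e^{2i\theta}\zeta(v)$. For example,
$$\zeta_0=-4\Big(\sum_lv_l^0\,\overline{v_l^1}\Big)^2$$
is equivariant and equals $1$ on $\Sigma_0$.

**Lemma 6.3.** *There is a smooth equivariant function $\zeta_1$ on $S^{4m-1}\setminus\mathcal Q$ that equals $1$ on $\Sigma\setminus\mathcal Q$.*

*Proof.* Using an invariant partition of unity, it suffices to construct $\zeta_1$ near each orbit of $e^{\theta D}$. If the orbit misses every $\Sigma_{jk}$, use $\zeta_0$.

Otherwise the orbit contains a point $v\in\Sigma_{jk}$, and the pair $j,k$ is unique by (6.2). Put
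$$A_i=j^2(v_j^i)^2-k^2(v_k^i)^2\quad(i=0,1),\qquad A_2=v_j^0\overline{v_j^1}-v_k^0\overline{v_k^1}.$$
The equations (6.1) say that $A_0+A_1=0$ and that $A_2$ is real. The first of these also holds on $\Sigma_0$. So if $A_1(v)\ne0$, use $-A_0/A_1$.

If $A_1(v)=0$, then $A_0(v)=0$, so $v_k^i=\pm(j/k)v_j^i$ for $i=0,1$. Since $v\notin\mathcal Q$, both components of $v_j$ are nonzero and the two signs are opposite. Hence $A_2(v)\ne0$. Also the blocks $v_j,v_k$ are not proportional, so the orbit misses $\Sigma_0$. Use $A_2/\overline{A_2}$. ∎

For each of the subspaces $V=V_{jk}^\pm$, let $d_V$ be the Euclidean distance to $V$. Put $d=\min_Vd_V$. For small $\eta$, let $\chi$ be a smooth function of $d$ with values in $[0,1]$, equal to $1$ for $d\le\eta$ and to $0$ for $d\ge2\eta$. Then
$$\zeta=\chi\zeta_0+(1-\chi)\zeta_1$$
is smooth and equivariant on the whole sphere.

Fix a smooth real function $\chi_1$ that vanishes near $0$ and has $\chi_1(1)=1$. Define
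$$\widetilde\Phi_k=\chi_1(|\zeta|)\,\Phi_k\circ\mathrm{rot}_\theta,\qquad\text{where }\theta\text{ is chosen so that }e^{2i\theta}\zeta(v)>0.$$
Where $\zeta=0$, set $\widetilde\Phi_k=0$. The angle $\theta$ is determined modulo $\pi$, so this is well defined by Lemma 5.1. The function $\widetilde\Phi_k$ is smooth, linear in $w$, and independent of $X$. It equals $\Phi_k$ wherever $\zeta=1$.

Let $\Theta$ be the vector formed by the differences $\widetilde\Phi_k-\Phi_k$, $0\le k\le n$, and their first two derivatives along the flow with $\delta=0$. It is smooth in the point of $\mathcal Y$ and in $\rho$, including at $\rho=0$.

Finally, put
$$\Psi=\eta\,\mathfrak m\sum_V\sqrt{\eta^2+d_V(v)^2},\qquad \mathfrak m=4|v^+|^2|v^-|^2=1-4\Big(\operatorname{Im}\sum_lv_l^0\overline{v_l^1}\Big)^2.$$
The imaginary part here is linear in $X$, and $d_V$ is independent of $X$. So $\Psi$ is a horizontal form.

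**Lemma 6.4.** *Fix $\nu$ and $\tau$, and let $\eta$ be small.*

1. *On $\mathcal Y$ we have $|\Theta|^2+|\Psi''|\le C_\eta\vartheta^2$, uniformly in $\rho\le\tau$.*
2. *There is $C_*$, independent of $\eta$, such that $|\Theta|^2\le C_*\Psi''+C\eta$ on $\mathcal Z_*$ when $\rho=0$.*

*Proof.* (1) We have $\zeta=1$ on $\Sigma_0$, and the flow with $\delta=0$ preserves the condition $v\in\Sigma_0$. So $\Theta$ vanishes there, which gives $|\Theta|\le C_\eta\vartheta$. Also $\mathfrak m,\mathfrak m',\mathfrak m''$ are all $O(\vartheta^2)$.

(2) On $\mathcal Z$ we have $\zeta=1+\chi(\zeta_0-1)$. The flow with $\rho=\delta=0$ preserves both $\mathcal Z$ and $\chi$. Hence on $\mathcal Z$, the function $\zeta$ and its first two flow derivatives are bounded independently of $\eta$. It follows that
$$|\Theta|^2\le C\,\mathbf 1_{\{d\le2\eta\}}\quad\text{on }\mathcal Z.\tag{6.5}$$

Fix $V$, and let $\perp$ denote projection to $V^\perp$. The function $u=\sqrt{\eta^2+d_V^2}$ is the length of the vector $\mathbf x=(\eta v,v^\perp)$, which satisfies $\mathbf x''=-\mathbf x$. So $u$ and $u'$ are bounded, and
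$$u''+u=\frac{|\mathbf x\wedge\mathbf x'|^2}{u^3}\ge\frac{\eta^2|w^\perp|^2}{u^3}.$$
Therefore
$$(\eta\,\mathfrak m\,u)''\ge\mathfrak m\,|w^\perp|^2(\eta/u)^3-C\eta.$$

Consider a point of $\mathcal Z_*$ with $v\in V=V_{jk}^\pm$. By (6.2) it lies in $\mathcal Z_{jk}$. Since $j\ne k$, the second equation of (6.1) gives $|v^+|=|v^-|$, so $\mathfrak m=1$. The formula for $w$ puts it in $V_{jk}^\mp$, so $w^\perp\ne0$.

By compactness, $\mathfrak m|w^\perp|^2\ge c$ on $\mathcal Z_*\cap\{d_V\le2\eta\}$ for all small $\eta$. Thus
$$\Psi''\ge c\,\mathbf 1_{\{d\le2\eta\}}-C\eta\quad\text{on }\mathcal Z_*.$$
Combine this with (6.5). ∎

## 7. Proof of the theorem

Write $\mathcal P=\omega^2-4\dot\omega^2$. We construct $h=h_1+h_2+h_3$ and $\psi$ satisfying (2.1).

**Step 1: control of $N$, and the choice of $\nu$.** By (3.4), (4.1) and (5.1), for small $\tau$,
$$\mathcal P\ge\tfrac12S_0^2-C\big(S_1^2+S_2^2+S_3^2\big)-C\big(R^2+\tau^6I^2+\tau^6N^2+\delta^2\rho^2|p|^2\big)-O(\delta^4).\tag{7.1}$$
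Here $C$ depends only on $m$.

Define $u=(u_0,\dots,u_n)$ by
$$u_k=\nu^{-2k}\big(S_{2k}+\delta\rho(\widetilde\Phi_k-\Phi_k)\big).$$
By Lemma 5.1, each $u_k$ is linear in $w$ and independent of $X$, and $u_0=S_0$.

Let $\mathbb A$ be the companion matrix of $x(x+1)^n$, so that $(\mathbb Au)_k=u_{k+1}$ for $k<n$. Equation (5.1) and Lemma 5.1 give
$$\begin{aligned}
|\dot u_k-\nu^{-2k}S_{2k+1}|&\le C_\nu\big(|R|+\delta\rho|\Theta|\big)+O(\delta^2),\\
|\nu^{-2}\ddot u-\mathbb Au|&\le C_\nu\big(\tau N+|\dot R|+\delta\rho|\Theta|\big)+O(\delta^2).
\end{aligned}$$
Apply Lemma 4.1 with $\ell u=u_0$ and $\kappa=\nu$. The vertical form $h_1=\frac12\nu^{-2}H(u)$ satisfies
$$\tfrac12S_0^2+\ddot h_1\ge c\sum_{k=0}^{2n+1}\nu^{-2k}S_k^2-C_\nu\Big(\tau^2N^2+R^2+\tau^6I^2+\delta^2\rho^2\big(|p|^2+|\Theta|^2\big)\Big)-O(\delta^4).$$
Here $c$ depends only on $m$.

Fix $\nu$ so small that half of the positive sum dominates the terms $C(S_1^2+S_2^2+S_3^2)$ in (7.1). By Lemma 5.1, the other half controls $N^2$. Thus, for all small $\tau$,
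$$\mathcal P+\ddot h_1\ge c_1N^2-C_1\Big(R^2+\tau^6I^2+\delta^2\rho^2\big(|p|^2+|\Theta|^2\big)\Big)-O(\delta^4),$$
with $c_1,C_1$ independent of $\tau$.

**Step 2: control of $\Pi$, and the choice of $\tau$.** Add the form $h_2$ of Lemma 4.2 for this value of $C_1$. Recall that $|z|\le N$ and $R^2+I^2=\delta^2|\Pi|^2$. The gain $c\tau^5I^2$ dominates the loss $C_1\tau^6I^2$. So we can fix $\tau$ so small that
$$\mathcal P+\ddot h_1+\ddot h_2\ge c_2\big(N^2+\delta^2|\Pi|^2\big)-C_2\delta^2\rho^2\big(|p|^2+|\Theta|^2\big)-O(\delta^4).$$

**Step 3: control of $p$.** Let $\mathbf s=(\sigma,(s_{jk})_{j<k})$. The sum of its entries is $\Pi$. Let $\mathbb A$ now be the diagonal matrix with the distinct entries $0$ and $-(\lambda_j-\lambda_k)^2$. Let $H$ be the form given by Lemma 4.1 for this matrix, with $\ell$ the sum of the entries. By (3.2),
$$h_3=c_2\,\delta^2\rho^{-2}H(\mathbf s)$$
is a vertical form.

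Along a trajectory, put $\hat{\mathbf s}=e^{-i\varphi}\mathbf s$, where $\dot\varphi=\varepsilon a_3$. Then $H(\hat{\mathbf s})=H(\mathbf s)$. By (3.3),
$$\ddot{\hat{\mathbf s}}=\rho^2\mathbb A\hat{\mathbf s}+O(\delta),\qquad \dot{\hat s}_{jk}=i\rho(\lambda_j-\lambda_k)e^{-i\varphi}(p_{jk}-p_{kj})+O(\delta).$$
Lemma 4.1 with $\kappa=\rho$ therefore gives
$$c_2\delta^2|\Pi|^2+\ddot h_3\ge c\,\delta^2|p|^2-O(\delta^4),$$
with $c$ independent of $\rho$. Hence, for small $\rho$,
$$\mathcal P+\ddot h\ge c\big(N^2+\delta^2|p|^2\big)-C_2\delta^2\rho^2|\Theta|^2-O(\delta^4).$$

By (5.3), we have $N^2\ge c\,\delta^2\rho^2|o|^2$. If $\delta$ is small in terms of $\rho$, then (5.3) also gives
$$N^2\ge\delta^2\Big(z^2+\sum_j|y_j|^2\Big)-O(\delta^4).$$
Set $\psi=C_2C_*\delta^2\rho^2\Psi$. We obtain
$$\delta^{-2}\big(\mathcal P+\ddot h+\psi''\big)\ge c_3\Delta^2+\rho^2\Gamma_\rho-O(\delta^2),\tag{7.2}$$
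where
$$\Gamma_\rho=c_3|o|^2+C_2\big(C_*\Psi''-|\Theta|^2\big).$$
The constants $c_3,C_2,C_*$ are independent of $\eta,\rho,\delta$. The functions $\Delta$ and $\Gamma_\rho$ are independent of $\delta$.

**Step 4: the choice of $\eta$, $\rho$ and $\delta$.** By Lemmas 6.2(1) and 6.4(2), we can fix $\eta$ so small that $\Gamma_0>0$ on $\mathcal Z_*$. By continuity, there is an open neighborhood $U$ of $\mathcal Z_*$ on which $\Gamma_\rho>0$ for all small $\rho$.

Outside $U$, Lemmas 6.1 and 6.4(1) give $|\Theta|^2+|\Psi''|\le C_{\eta,U}\Delta^2$. So for small $\rho$,
$$c_3\Delta^2+\rho^2\Gamma_\rho\ge\tfrac12c_3\Delta^2+c_3\rho^2|o|^2\quad\text{on }\mathcal Y\setminus U.$$
At a zero of $\Delta$ outside $U$ we have $\vartheta=0$, and then $o\ne0$ by Lemma 6.2(2).

Fix such a $\rho>0$. The continuous function $c_3\Delta^2+\rho^2\Gamma_\rho$ is now positive on the compact manifold $\mathcal Y$. By (7.2), inequality (2.1) holds for all sufficiently small $\delta>0$. Proposition 2.1 gives a metric of positive sectional curvature on $M=S^2\times S^{4m-1}$.

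Finally, the map $(v,w)\mapsto(-v,-w)$ preserves $\omega$ and commutes with both derivatives in (2.1). Averaging $h$ and $\psi$ over this involution preserves (2.1). The resulting metric descends to $S^2\times\mathbb{RP}^{4m-1}$. ∎
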